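\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\def\R{{\bf R}}\def\C{{\bf C}}\def\Z{{\bf Z}}\def\N{{\bf N}}\def\CP{{\bf CP}}
\def\cH{{\cal H}}\def\cT{{\cal T}}\def\Sg{\Sigma}
\def\hb{\hfill\rule{0.16cm}{0.2cm}\medskip}
\newcommand{\st}[1]{\medskip\noindent{\bf #1}\ }

\title{The possible numbers of closed characteristics\\ on compact convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Wang, Hu and Long proved that a $C^3$ compact convex hypersurface in $\R^6$ carries at least three closed characteristics. They conjectured that in $\R^{2n}$ the number is always $n$ or infinite. We determine all the possible numbers. For $n\ge3$ and $2\le r<2n-2$, the number of closed characteristics on a $C^r$ compact convex hypersurface in $\R^{2n}$ can be any integer $\ge n$ or infinity, and nothing else. In particular their conjecture, and their companion conjecture on irrational ellipticity, are false for every $n\ge3$. The examples are centrally symmetric, close to a round sphere, and $C^\infty$ outside the additional orbits. The lower bound $n$, known for $C^\infty$ hypersurfaces, is proved here in class $C^2$. Whether $C^\infty$ counterexamples exist remains open.}
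\end{abstract}

\section{Introduction and main results}

For a real number $r\ge2$, let $\cH^r(2n)$ be the set of $C^r$ hypersurfaces $\Sg\subset\R^{2n}$ which bound a compact convex neighborhood of the origin and have positive definite second fundamental form. Non-integer values of $r$ refer to H\"older classes. A {\it closed characteristic} $(\tau,y)$ on $\Sg$ is a solution of
\begin{equation}\label{1.1}
\dot y=JN_\Sg(y),\qquad y(\tau)=y(0),\qquad \tau>0.
\end{equation}
Here $J$ is the standard complex structure and $N_\Sg(y)$ is the outward normal with $N_\Sg(y)\cdot y=1$. The solution is {\it prime} if $\tau$ is its minimal period. We identify solutions with the same image and write $\cT(\Sg)$ for the resulting set. An irrational ellipsoid has $^\#\cT(\Sg)=n$, and a round sphere has $^\#\cT(\Sg)=+\infty$ when $n\ge 2$.

Rabinowitz \cite{Rab} and Weinstein \cite{Wei} showed that $\cT(\Sg)$ is never empty. The lower bound was raised to $2$ in \cite{EkL,EkH,Szu} and to $[n/2]+1$ by Long and Zhu \cite{LoZ}. Wang, Hu and Long \cite{WHL} obtained the sharp bound $3$ on $\cH^3(6)$, and Wang \cite{Wan} obtained the sharp bound for $n=4$. \c Cineli, Ginzburg and G\"urel \cite{CGG1} then proved $^\#\cT(\Sg)\ge n$ for all $n$ when $\Sg$ is $C^\infty$, even under dynamical convexity.

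The remaining question is which numbers above $n$ occur. Conjecture 1.5 of \cite{WHL} asserts that
\begin{equation}\label{1.2}
\{\,^\#\cT(\Sg)\mid\Sg\in\cH^3(2n)\}=\{n\}\cup\{+\infty\}.
\end{equation}
Conjecture 1.6 of \cite{WHL} asserts that all closed characteristics are irrationally elliptic when there are finitely many. For smooth hypersurfaces in $\R^4$ the dichotomy is a theorem of Hofer, Wysocki and Zehnder \cite{HWZ}. For smooth non-degenerate hypersurfaces it was proved in \cite{CGG1} under central symmetry, and in \cite{CGG2} for $n=3$. As noted in \cite{CGG2}, all previously known examples with finitely many closed characteristics have the periodic orbit data of an irrational ellipsoid.

Our main result computes the left hand side of \eqref{1.2}.

\st{Theorem 1.1.} {\it Let $n\ge3$ and $2\le r<2n-2$. Then
$$\{\,^\#\cT(\Sg)\mid\Sg\in\cH^r(2n)\}=\{n,\,n+1,\,n+2,\,\dots\}\cup\{+\infty\}.$$
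In particular this holds with $r=3$ for every $n\ge3$.}

\medskip
The principal new ingredient is the following family of examples.

\st{Theorem 1.2.} {\it Let $n\ge3$, $2\le r<2n-2$ and $k\in\N$. Arbitrarily $C^r$-close to a round sphere there is a $\Sg\in\cH^r(2n)$, invariant under all the maps $e^{\theta J}$, with $^\#\cT(\Sg)=n+k$. Near $n$ of its closed characteristics, $\Sg$ coincides with an irrational ellipsoid. The other $k$ have all Floquet multipliers equal to $1$, and $\Sg$ is $C^\infty$ outside them.}

\medskip
Thus Conjectures 1.5 and 1.6 of \cite{WHL} both fail for every $n\ge3$. Moreover, no fixed finite degree of smoothness makes them true in all dimensions. The other half of Theorem 1.1 is the lower bound.

\st{Theorem 1.3.} {\it Let $n\ge2$ and $\Sg\in\cH^2(2n)$. Then $^\#\cT(\Sg)\ge n$. If $^\#\cT(\Sg)<+\infty$, there are $n$ prime closed characteristics whose periods have pairwise irrational ratios.}

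\medskip
For $C^\infty$ hypersurfaces this bound is due to \cite{CGG1}. We follow the strategy of that paper, which combines a bound on the lifetime of homology classes, the Smith inequality and index recurrence (see also \cite{She}). What we add is a proof by the dual action principle, valid in the classes where Theorem 1.2 lives.

Franks \cite{Fra} proved that a Hamiltonian diffeomorphism of $S^2$ has two or infinitely many periodic points. Hofer and Zehnder \cite[p.~263]{HoZ} conjectured an analogue in higher dimensions, and Shelukhin \cite{She} proved it with fixed points counted homologically. With the ordinary count it fails in finite smoothness.

\st{Corollary 1.4.} {\it For $n,r,k$ as in Theorem 1.2, there is an autonomous $C^r$ Hamiltonian on $\CP^{n-1}$ whose time-one map has exactly $n+k$ periodic points, all of them fixed.}

\st{Remark 1.5.} We do not decide the dichotomy for $r\ge2n-2$, and in particular not for $C^\infty$ hypersurfaces. Nor do our examples bear on its non-degenerate version. The additional orbits can be removed by an arbitrarily $C^r$-small perturbation, so there is no conflict with the homological results of \cite{CGG1,CGG2,She}.

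\medskip
The paper is arranged as follows.

$\langle1\rangle$ In Section 2 we bring a linear quasi-periodic flow to rest at one point without creating other periodic orbits. We conjugate the flow repeatedly, each time slowing it down in a smaller cube. The time lost there is recovered during other passages of the same orbits through the preceding cube. Successive conjugation goes back to Anosov and Katok \cite{AnK}, and rest points in area preserving flows on the torus were studied by Kochergin \cite{Koc}. In contrast with \cite{AnK}, our frequency is fixed and badly approximable.

$\langle2\rangle$ In Section 3 we place this flow in $\CP^{n-1}$ and lift it to a perturbation of the Hopf flow, in the spirit of Katok \cite{Kat}. This proves Theorem 1.2 and Corollary 1.4.

$\langle3\rangle$ In Section 4 we set up the Morse theory of the dual action functional. In Section 5 we show that its sublevel sets are mod $2$ homology spheres, and we prove Theorems 1.3 and 1.1.

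Throughout, $\N$ is the set of positive integers, $[a]$ is the integer part of $a\in\R$, and homology has coefficients in $\Z_2$.

\section{A Hamiltonian with a single rest point}

Put $d=n-2\ge1$ and fix $r$ with $2\le r<2d+2$. In this section $|\cdot|$ is the maximum norm. Write points of $\R^{2d+2}$ as $z=(x,\xi,w)$, where $x,\xi\in\R$ and $w=(q,p)\in\R^d\times\R^d$. Let
$$\omega=dx\wedge d\xi+\omega',\qquad \omega'=\sum_i dq_i\wedge dp_i,\qquad Q=[-1,1]^{2d+2}.$$
The Hamiltonian vector field of $h$ is defined by $\omega(X_h,\cdot)=dh$, so that $X_\xi=\partial_x$. A lattice $\Gamma\subset\R\times\R^d$ acts by translations in $(x,q)$. We denote the quotient by $W_\Gamma$ and the projection by $z\mapsto\bar z$.

Let $\beta_i=2^{i/(d+1)}$ for $1\le i\le d$, and
$$\Gamma_0=\{(l,\,j-l\beta)\mid l\in\Z,\ j\in\Z^d\}.$$
This lattice has covolume $1$. The numbers $1,\beta_1,\dots,\beta_d$ form a basis of a real number field, so $\beta$ is badly approximable \cite[Chapter V]{Cas1}. That is, for some $c\in(0,1]$,
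\begin{equation}\label{2.1}
|l|\,|v|^d\ge c\qquad\text{for all }(l,v)\in\Gamma_0\setminus\{0\}\text{ with }|v|<1.
\end{equation}
In particular the flow of $\xi$ on $W=W_{\Gamma_0}$ has no periodic orbit.

\st{Proposition 2.1.} {\it For every sufficiently small $\rho>0$ there is an $h\in C^r(W,\R)$ with the following properties.

(i) $h=\xi$ outside the image of $\rho Q$, and $h$ is $C^\infty$ outside $o=\bar0$.

(ii) The first and second derivatives of $h$ vanish at $o$.

(iii) The flow of $h$ has no rest point and no periodic orbit other than $o$.}

\subsection{One step of the construction}

Put $\kappa=4^{-d-2}c$. Call a lattice $\Gamma$ of covolume $V$ {\it admissible} if $V\ge1/\kappa$ and
\begin{equation}\label{2.2}
|l|\,|v|^d\ge cV\qquad\text{for all }(l,v)\in\Gamma\setminus\{0\}\text{ with }|v|\le2.
\end{equation}
Then $cV\ge4^{d+2}$, so the projection to $W_\Gamma$ is injective on $Q$.

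For $0<\lambda<1/10$ set
$$a=8\lambda^2,\qquad K=[4^{-d-1}\kappa a^{-d}],\qquad e=2\lambda^2/K.$$
As $\lambda\to0$ we have $K\to\infty$ and $e=O(\lambda^{2d+2})$. Since $r<2d+2$, we can fix $\lambda$ so that
\begin{equation}\label{2.3}
K\ge2,\qquad e<\lambda^r.
\end{equation}
Define two diagonal maps by
$$D(x,\xi,q,p)=\Big(\frac K2x,\ e\xi,\ aq,\ \frac p8\Big),\qquad
D'(x,\xi,q,p)=\Big(\frac x2,\ 2\lambda^2\xi,\ aq,\ \frac p8\Big).$$
Both multiply $\omega$ by $\lambda^2$.

\st{Lemma 2.2.} {\it For every admissible $\Gamma$ there is a $C^\infty$ symplectomorphism $\Xi$ of $W_\Gamma$ such that:

(i) $\Xi$ is the identity outside $\{|\xi|\le1,\ |p|\le1\}$.

(ii) $\Xi(\overline{Dz})=\overline{\lambda z}$ for all $z\in Q$.

(iii) $\xi\circ\Xi^{-1}-\xi$ vanishes outside the image of $Q$. On $Q$ it is given by a function $F\in C_c^\infty({\rm int}\,Q)$ whose derivatives of each order are bounded independently of $\Gamma$.}

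\st{Proof.} We proceed in three steps.

\smallskip
{\bf Step 1.} {\it A thin tube which passes through $Q$ many times.}

Let $\ell=\kappa Va^{-d}\ge1$ and
$$Z=\{|x|\le\ell+1,\ |\xi|\le\tfrac12,\ |q|\le2a,\ |p|\le\tfrac12\}.$$
If $|l|\le2\ell+2$ and $|v|\le4a$, then $|l||v|^d\le4^{d+1}\kappa V<cV$. By \eqref{2.2}, the projection is therefore injective on $Z$.

Van der Corput's theorem \cite[Chapter III]{Cas2} says that a symmetric convex body in $\R^{d+1}$ of volume greater than $2^{d+1}KV$ contains at least $K$ pairs $\pm\gamma$ of nonzero lattice points. The box $\{|l|\le\ell,\ |v|\le1/4\}$ has volume $2^{1-d}\ell\ge2^{d+3}KV$. Hence it contains distinct lattice points
$$\gamma_j=(l_j,v_j),\qquad -K\le j\le K,\qquad \gamma_{-j}=-\gamma_j.$$
By \eqref{2.2} we have $|l_i-l_j|>2$ for $i\ne j$. Translation by $-\gamma_j$ carries $Z\cap\{|x-l_j|<1\}$ into ${\rm int}\,Q$.

\smallskip
{\bf Step 2.} {\it Moving time from the other passages to the central one.}

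Fix three smooth functions, independent of $\Gamma$:
\begin{itemize}
\item an even function $\phi:\R\to[0,1]$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$;
\item a function $\chi:\R^{2d}\to[0,1]$, supported in $\{|q|<2a,\ |p|<\frac12\}$ and equal to $1$ near $\{|q|\le a,\ |p|\le\frac18\}$;
\item a function $\eta:\R\to\R$, supported in $(-\frac12,\frac12)$, with $\eta(\zeta)=\zeta$ on $[-e,e]$ and $-\frac1{2K}\le\eta'\le1$.
\end{itemize}
Such an $\eta$ exists because $e+2Ke\le5\lambda^2<1/20$. Define $g$ by $g(0)=0$ and
$$g'(x)=(K-1)\Big(\phi(x)-\frac1{2K}\sum_{0<|j|\le K}\phi(x-l_j)\Big).$$
The right hand side is even and has integral zero. Hence $g$ has compact support in $(-\ell-1,\ell+1)$. Also $g(x)=(K-1)x$ for $|x|\le\frac12$, and $-\frac12\le g'\le K$.

Considering the two signs of $g'$ separately, we get $1+g'(x)\eta'(\zeta)\chi(w)\ge\frac12$. So the equation
\begin{equation}\label{2.4}
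\xi=\zeta+g'(x)\eta(\zeta)\chi(w)
\end{equation}
defines a smooth function $\zeta=\zeta(x,\xi,w)$. Let $\psi^s$ be the Hamiltonian flow of $\chi$ on $(\R^{2d},\omega')$, and put
$$\Theta(x,\xi,w)=\big(x+g(x)\eta'(\zeta)\chi(w),\ \ \zeta,\ \ \psi^{g(x)\eta(\zeta)}(w)\big).$$
The pull-back of $\omega'$ by $(s,w)\mapsto\psi^s(w)$ is $\omega'+ds\wedge d\chi$. Using $(x,\zeta,w)$ as coordinates, we obtain
\begin{align*}
\Theta^*\omega&=(1+g'\eta'\chi)\,dx\wedge d\zeta+g\eta'\,d\chi\wedge d\zeta+\omega'+g'\eta\,dx\wedge d\chi+g\eta'\,d\zeta\wedge d\chi\\
&=dx\wedge d(\zeta+g'\eta\chi)+\omega'=\omega.
\end{align*}
The map $\Theta$ is the identity outside a compact subset of ${\rm int}\,Z$. Being a proper local diffeomorphism of $\R^{2d+2}$, it is a diffeomorphism, and it preserves $Z$. By Step 1 it induces a symplectomorphism of $W_\Gamma$, equal to the identity outside the image of $Z$. We still call it $\Theta$.

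On $D'Q$ we have $g'=K-1$, $\chi=1$, $d\chi=0$ and $|\xi|\le Ke$. There $\zeta=\xi/K$ and $\Theta(x,\xi,w)=(Kx,\xi/K,w)$. Thus
\begin{equation}\label{2.5}
\Theta(D'z)=Dz\qquad\text{for }z\in Q.
\end{equation}

The function $\xi\circ\Theta-\xi=\zeta-\xi$ vanishes wherever $g'(x)=0$. Consider it on $Z\cap\{|x-l_j|<1\}$ and translate by $-\gamma_j$. By \eqref{2.4}, the result is a translate in $q$ of one of two fixed functions, one for $j=0$ and one for $j\ne0$. Therefore, on $W_\Gamma$, the function $\xi\circ\Theta-\xi$ is supported in the image of ${\rm int}\,Q$, and there it is a sum of $2K+1$ such translates. Its derivatives are bounded independently of $\Gamma$.

\smallskip
{\bf Step 3.} {\it Turning the box $D'Q$ into a cube.}

The diagonal maps $(\lambda D'^{-1})^s$ form a linear Hamiltonian flow. For $0\le s\le1$ they send $D'Q$ onto $\lambda^sD'^{\,1-s}Q\subset\frac12Q$. Multiply the quadratic Hamiltonian of this flow by a cut-off function which is supported in ${\rm int}\,Q$ and equals $1$ near $\frac12Q$. The resulting time-one map $S$ is independent of $\Gamma$, is supported in ${\rm int}\,Q$, and satisfies $S(D'z)=\lambda z$ on $Q$.

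Regard $S$ as a map of $W_\Gamma$ and put $\Xi=S\circ\Theta^{-1}$. Then (i) is clear and (ii) follows from \eqref{2.5}. Finally, (iii) follows from Step 2 and the identity
$$\xi\circ\Xi^{-1}-\xi=(\xi\circ\Theta-\xi)\circ S^{-1}+(\xi\circ S^{-1}-\xi).$$
\hb

\subsection{Passage to the limit}

\st{Proof of Proposition 2.1.} Let $\rho\le1/4$ and $\rho^{d+1}\le\kappa$. For $i\ge0$ put
$$L_i=\rho D^i,\qquad \rho_i=\rho\lambda^i,\qquad \Gamma_i=L_i^{-1}\Gamma_0.$$
Since $Ka^d\le1$, the covolume of $\Gamma_i$ is $\rho^{-d-1}(Ka^d/2)^{-i}\ge1/\kappa$. Since $2\rho a^i<1$, the estimate \eqref{2.1} implies \eqref{2.2} for $\Gamma_i$. So every $\Gamma_i$ is admissible.

The map $L_i$ induces a diffeomorphism $W_{\Gamma_i}\to W$ which multiplies $\omega$ by a constant, and $\xi\circ L_i=\rho e^i\xi$. Conjugating the map of Lemma 2.2 by $L_i$ gives a symplectomorphism $\Xi_i$ of $W$ with
\begin{equation}\label{2.6}
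\Xi_i(\overline{L_{i+1}z})=\overline{L_i(\lambda z)},\qquad
(\xi\circ\Xi_i^{-1}-\xi)(\overline{L_iz})=\rho e^iF_i(z)\qquad(z\in Q).
\end{equation}
The function $\xi\circ\Xi_i^{-1}-\xi$ vanishes outside the image of $L_iQ$. The functions $F_i\in C_c^\infty({\rm int}\,Q)$ have bounds on all derivatives which are uniform in $i$.

Define $\Psi_0={\rm id}$, $\Psi_{i+1}=\Psi_i\circ\Xi_i$ and $h_i=\xi\circ\Psi_i^{-1}$. Let $Q_i\subset W$ be the image of $\rho_iQ$. By \eqref{2.6} and induction,
$$\Psi_i(\overline{L_iz})=\overline{\rho_iz}\qquad\text{for }z\in Q.$$
Since $h_{i+1}-h_i=(\xi\circ\Xi_i^{-1}-\xi)\circ\Psi_i^{-1}$, this difference vanishes outside $Q_i$. On $Q_i$ we have
\begin{equation}\label{2.7}
h_i=(e/\lambda)^i\,\xi,\qquad (h_{i+1}-h_i)(\bar z)=\rho e^iF_i(z/\rho_i).
\end{equation}
Hence $\|h_{i+1}-h_i\|_{C^r}\le C(e\lambda^{-r})^i$ with $C$ independent of $i$. By \eqref{2.3}, the $h_i$ converge in $C^r$ to a function $h$, and $h=h_i$ outside $Q_i$. This proves (i). Since $r\ge2$ and $e<\lambda$, the first formula in \eqref{2.7} gives (ii).

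Consider a rest point or periodic orbit of $h$ other than $o$. The vector field $X_h$ is $C^1$, so this compact orbit does not contain $o$. It therefore misses $Q_i$ for large $i$, and it is a rest point or periodic orbit of $h_i$. This is impossible, because $\Psi_i$ conjugates the flow of $\xi$ to that of $h_i$. This proves (iii). \hb

\st{Remark 2.3.} The restriction on $r$ is inherent in this scheme. The volume preserving map $\Psi_i^{-1}$ sends the cube $Q_i$ into $\{|\xi|\le\rho e^i,\ |p|\le\rho\}$. Comparing volumes forces $e\ge\lambda^{2d+2}$.

\section{Proofs of Theorem 1.2 and Corollary 1.4}

Identify $\R^{2n}$ with $\C^n$, with coordinates $z_0,\dots,z_{n-1}$. Regard $\CP^{n-1}$ as the symplectic reduction of the sphere $\pi|z|^2=1$. Put $I_j=\pi|z_j|^2$ and $\theta_j=(\arg z_j-\arg z_0)/2\pi$ for $1\le j\le n-1$. These are action-angle coordinates, with $\omega=\sum d\theta_j\wedge dI_j$, on the set where all $z_j\ne0$. The actions range over an open simplex $\Delta$. Let
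$$(\alpha_0,\dots,\alpha_{n-1})=(0,1,\beta_1,\dots,\beta_d),\qquad h_*=\sum_{j\ge1}\alpha_jI_j.$$
For $I^*\in\Delta$, the formulas
$$x=\theta_1,\qquad q_i=\theta_{i+1}-\beta_i\theta_1,\qquad \xi=h_*(I)-h_*(I^*),\qquad p_i=I_{i+1}-I^*_{i+1}$$
identify this set symplectically with an open subset of $W$.

Choose $k$ distinct points $I^*\in\Delta$. Take $\rho$ so small that the corresponding compact sets $\{|\xi|\le\rho,\ |p|\le\rho\}$ lie over $\Delta$ and are disjoint. Let $U\subset\CP^{n-1}$ be their union. On each of them replace $h_*$ by $h_*(I^*)+h$, with $h$ from Proposition 2.1. This gives a function $\tilde h\in C^r(\CP^{n-1},\R)$.

Outside $U$ the flow of $\tilde h$ is that of $h_*$, which preserves all the $I_j$. Hence $U$ and its complement are invariant. In $U$ the flow has exactly $k$ rest points $o_1,\dots,o_k$ and no other periodic orbit.

\st{Proof of Corollary 1.4.} Choose $s>0$ such that $s(\alpha_i-\alpha_j)$ is irrational for all $i\ne j$. Outside $U$, the time-one map of $s\tilde h$ is a linear rotation whose only periodic points are the $n$ coordinate points. In $U$ its only periodic points are $o_1,\dots,o_k$. \hb

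\st{Proof of Theorem 1.2.} For $\epsilon>0$ define
$$H(z)=\pi|z|^2\big(1+\epsilon\tilde h(\C z)\big),\qquad \Sg=H^{-1}(1).$$
The function $H$ is homogeneous of degree $2$ and invariant under $e^{\theta J}$. As $\epsilon\to0$, it tends to $\pi|z|^2$ in $C^r$ on compact subsets of $\C^n\setminus\{0\}$. So for small $\epsilon$ its Hessian is positive definite, $\Sg\in\cH^r(2n)$, and $\Sg$ is as $C^r$-close to a round sphere as we wish. The $\alpha_j$ are distinct, so we may also require that
\begin{equation}\label{3.1}
\frac{1+\epsilon\alpha_i}{1+\epsilon\alpha_j}\ \text{ is irrational for all } i\ne j.
\end{equation}
Indeed, this excludes only countably many $\epsilon$.

On $\Sg$ we have $H'=2N_\Sg$. Thus closed characteristics are the periodic orbits of $\dot z=JH'(z)$ on $\Sg$, up to a change of the time scale. This flow preserves $|z|$ and commutes with dilations. Radial projection therefore identifies its orbits on $\Sg$ with those on the sphere $\pi|z|^2=1$, where it covers the flow of $\epsilon\tilde h$ on $\CP^{n-1}$.

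Over the complement of $U$ we have $H=\pi\sum(1+\epsilon\alpha_j)|z_j|^2$. By \eqref{3.1}, the periodic orbits there are exactly the $n$ coordinate circles.

A periodic orbit over $U$ projects to a rest point or a periodic orbit in $U$. So it lies in the fiber over some $o_i$. Conversely, each of these $k$ fibers is an invariant circle on which $H'\ne0$, and hence is a closed characteristic. Therefore $^\#\cT(\Sg)=n+k$.

The Hessian of $\tilde h$ vanishes at $o_i$, so the linearized return map transverse to the fiber over $o_i$ is the identity. All Floquet multipliers of this orbit thus equal $1$. The smoothness assertion follows from Proposition 2.1(i). \hb

\section{A variational structure and its critical modules}

In Sections 4 and 5 we fix $\Sg\in\cH^2(2n)$ and assume:

\medskip\noindent
(F) {\it $\Sg$ has only finitely many prime closed characteristics $(\tau_j,y_j)$, $1\le j\le k$, ordered so that $\tau_1\le\dots\le\tau_k$.}

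\medskip
Write $y_j^m=(m\tau_j,y_j)$. The numbers $m\tau_j$ are called {\it periods}, and all other positive numbers are called {\it regular}.

Let $H$ be one half of the square of the gauge function of $\Sg$, so that $H'=N_\Sg$ on $\Sg$. Its Fenchel transform $G$ is homogeneous of degree $2$, uniformly convex, $C^{1,1}$, and $C^2$ away from $0$. For a prime $(\tau,y)$, let $\gamma_y$ be the fundamental solution of $\dot w=JH''(y)w$, and set
\begin{equation}\label{4.1}
i(y^m)=\sum_{0<s<m\tau}\dim\ker(\gamma_y(s)-I),\qquad \nu(y^m)=\dim\ker(\gamma_y(m\tau)-I).
\end{equation}
Both $y$ and $\dot y$ solve the linearized equation, so $\nu(y^m)\ge2$. This nullity is larger by one than that of \cite{WHL}.

\subsection{Sublevel sets of the dual action}

We use the dual action principle of Clarke and Ekeland \cite{Eke}. Let $E$ be the space of $L^2$ maps $\R/\Z\to\R^{2n}$ with mean zero, with $S^1$ acting by time shifts. Let $Mu$ be the primitive of $u$ with mean zero. For $t>0$ put
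$$A(u)=-\frac12\int_0^1Ju\cdot Mu,\qquad \Phi_t(u)=\int_0^1G(-Ju)-tA(u),\qquad Y_t=\{u\in E\mid\Phi_t(u)<0\}.$$
Here $A(u)$ is the symplectic area of the loop $Mu$. If $u=\sum_{l\ne0}e^{2\pi lJs}u_l$, then $A(u)=\sum|u_l|^2/(4\pi l)$. We have $A>0$ on $Y_t$. Hence the sets $Y_t$ increase with $t$, and they are nonempty for large $t$.

A point $u$ is critical for $\Phi_t$ exactly when $G'(-Ju)-tMu$ is constant. Equivalently, $z=G'(-Ju)$ is a $1$-periodic solution of $\dot z=tJH'(z)$. So the nonzero critical points of $\Phi_t$ correspond, up to scaling and time shift, to the $y_j^m$ with $m\tau_j=t$. By homogeneity, $\Phi_t$ vanishes at these points. At such a point the quadratic form
\begin{equation}\label{4.2}
v\longmapsto\int_0^1G''(-Ju)Jv\cdot Jv-2tA(v)
\end{equation}
has index $i(y_j^m)$ and nullity $\nu(y_j^m)$. Its kernel consists of the derivatives of the periodic solutions of the linearized equation. See \cite[Section I.4]{Eke}.

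The next lemma replaces the Smith inequality and the bound on the lengths of bars which are used for symplectic homology in \cite{CGG1}.

\st{Lemma 4.1.} {\it (i) The fixed point set of $\Z_m\subset S^1$ in $Y_{mt}$ is homeomorphic to $Y_t$.

(ii) If $Y_L\ne\emptyset$, then the inclusion $Y_t\to Y_{t+L}$ is null-homotopic for every $t>0$.}

\st{Proof.} The fixed loops are those of the form $u(s)=v(ms)$, and for them $\Phi_{mt}(u)=\Phi_t(v)$. This proves (i).

For $0<\sigma\le1$ and $u,v\in E$, let $u*_\sigma v$ equal $u(s/\sigma)$ on $[0,\sigma]$ and $v((s-\sigma)/(1-\sigma))$ on $(\sigma,1]$. Symplectic area is additive, so $A(u*_\sigma v)=\sigma^2A(u)+(1-\sigma)^2A(v)$. Consequently
$$\Phi_{t+L}(u*_\sigma v)=\sigma\,\Phi_{\sigma(t+L)}(u)+(1-\sigma)\,\Phi_{(1-\sigma)(t+L)}(v).$$
Fix $v\in Y_L$ and put $\sigma_0=t/(t+L)$. First deform $u\in Y_t$ through $u*_\sigma0$, with $\sigma$ decreasing from $1$ to $\sigma_0$. Then follow $((1-\mu)u)*_{\sigma_0}(\mu v)$ for $0\le\mu\le1$. By the formula above, both homotopies stay in $Y_{t+L}$. The second one ends at a point independent of $u$. \hb

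We next reduce to finite dimensions, as in \cite{Vit} and \cite[Lemma 3.4]{WHL}.

\st{Lemma 4.2.} {\it Let $t_*$ be large. There are a finite dimensional sphere with an orthogonal $S^1$-action, and an invariant $C^1$ function $f<t_*$ on an invariant open subset of it, with the following properties.

(i) For $t<t_*$ the set $\{f\le t\}$ is compact. There are equivariant homotopy equivalences $Y_t\to\{f<t\}$ which commute with the inclusions.

(ii) The critical orbits of $f$ correspond to the $y_j^m$ with $m\tau_j<t_*$. The orbit of $y_j^m$ has critical value $m\tau_j$ and isotropy group $\Z_m$. Near it $f$ is $C^2$, with Morse index $i(y_j^m)$ and nullity $\nu(y_j^m)-1$.

(iii) We have $k\ge1$, and $Y_t\neq\emptyset$ if and only if $t>\tau_1$. Moreover $f\ge m\tau_1$ at all points fixed by $\Z_m$.}

\st{Proof.} Let $E_N$ be the span of the Fourier modes $1\le l\le N$. For large $N$, all $\Phi_t$ with $t\le t_*+1$ are uniformly convex in the directions of $E_N^\perp$. For $g\in E_N$, let $u_t(g)$ be the unique minimum point of $\Phi_t$ on $g+E_N^\perp$, and let $\varphi_t(g)=\Phi_t(u_t(g))$. Then $u_t(g)$ is continuous in $(t,g)$ and equivariant. The function $\varphi$ is $C^1$ in $(t,g)$ and homogeneous of degree $2$ in $g$.

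If $g\ne0$, then $\varphi_t(g)>0$ for small $t$, and $\partial_t\varphi_t(g)=-A(u_t(g))<0$ whenever $\varphi_t(g)\le0$. So the equation $\varphi_{f(g)}(g)=0$ defines a $C^1$ function $f$ on the part of the unit sphere of $E_N$ where $\varphi_{t_*}<0$. On the sphere we have $\{f<t\}=\{\varphi_t<0\}$ and $\{f\le t\}=\{\varphi_t\le0\}$. The orthogonal projection $Y_t\to\{\varphi_t<0\}\subset E_N\setminus\{0\}$ has convex fibers and the section $u_t$. Composing it with radial projection gives (i).

By homogeneity, $g$ is a critical point of $f$ with value $t$ exactly when $u=u_t(g)$ is a critical point of $\Phi_t$. Such a $u$ is continuous and nowhere zero. So near $u$, the equation defining $u_t(g)$ is of class $C^1$ in the space of continuous loops. Its linearization along $E_N^\perp$ is Fredholm of index zero, and it is injective by convexity. By the implicit function theorem, $u_t(g)$ is $C^1$ in $(t,g)$ there. Hence $\varphi$ and $f$ are $C^2$ there.

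The form \eqref{4.2} is positive on $E_N^\perp$, so it has the same index and nullity as $\varphi_t''(g)$. The radial direction lies in the kernel of $\varphi_t''(g)$, and the Hessian of $f$ is a positive multiple of the restriction of $\varphi_t''(g)$ to the tangent space of the sphere. This proves (ii).

The minimum of $f$ is its least critical value $\tau_1$. Together with Lemma 4.1(i), this gives (iii). \hb

\subsection{Critical modules}

\st{Proposition 4.3.} {\it Let $s<t$ be regular. If there is no period between them, then $H_*(Y_t,Y_s)=0$. If there is exactly one period $T_0$ between them, then
\begin{equation}\label{4.3}
\sum_l\dim H_l(Y_t,Y_s)\,X^l=(1+X)\sum_{m\tau_j=T_0}P_{j,m}(X).
\end{equation}
Here $P_{j,m}$ is a polynomial with non-negative integer coefficients, whose terms have degrees between $i(y_j^m)$ and $i(y_j^m)+\nu(y_j^m)-2$. If $\nu(y_1^m)=\nu(y_1)$, then $P_{1,m}=X^{i(y_1^m)}$.}

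\st{Proof.} Apply Lemma 4.2 with $t_*>t$. By the deformation lemmas, $H_*(Y_t,Y_s)$ is the direct sum of the critical modules of the critical circles at level $T_0$ \cite[Chapter I]{Cha}.

Let $g$ lie on the circle of $y_j^m$, and let $B$ be a small $\Z_m$-invariant normal disk to this circle at $g$. Then $g$ is an isolated critical point of $f|_B$, of index $i(y_j^m)$ and nullity $\nu(y_j^m)-2$. Let $V_l$ be its critical groups.

We use the Gromoll--Meyer shifting theorem \cite{GrM}, in the $C^2$ form of \cite[Chapter 8]{MaW}. It says that the $V_l$ are the critical groups of the restriction of $f$ to a characteristic manifold, shifted by the index. This manifold is a graph over a neighborhood of $0$ in the kernel of the Hessian. It follows that the $V_l$ are finite dimensional and vanish outside the stated range of degrees.

A tubular neighborhood of the circle is the mapping torus of a generator $\vartheta$ of $\Z_m$ acting on $B$. Let $k_l$ be the common dimension of the kernel and the cokernel of $1-\vartheta_*$ on $V_l$. By the Wang exact sequence, the critical module of the circle has dimension $k_l+k_{l-1}$ in degree $l$. This gives \eqref{4.3} with $P_{j,m}=\sum k_lX^l$.

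Now let $j=1$ and $\nu(y_1^m)=\nu(y_1)$. Every $m\tau_1$-periodic solution of the linearized equation is then $\tau_1$-periodic. Hence $\Z_m$ acts trivially on the kernel of the Hessian. The characteristic manifold is the unique local solution of an equivariant equation over this kernel, so it is fixed pointwise by $\Z_m$. By Lemma 4.2(iii), $f\ge m\tau_1=f(g)$ on it. Thus $g$ is an isolated minimum on the characteristic manifold. So $V_*$ is $\Z_2$, concentrated in degree $i(y_1^m)$, and $\vartheta_*$ is the identity. \hb

Two consequences will be used below. First, for regular $t$ the total Betti number $b(t)$ of $Y_t$ is finite, and the Euler characteristic of $Y_t$ is zero. Second, if $s<t$ are regular and $H_l(Y_t,Y_s)\ne0$, then there is a $y_j^m$ with
\begin{equation}\label{4.4}
s<m\tau_j<t,\qquad i(y_j^m)\le l\le i(y_j^m)+\nu(y_j^m)-1.
\end{equation}

\section{Proofs of Theorems 1.3 and 1.1}

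\subsection{Facts from index iteration theory}

Let $(\tau,y)$ be prime, and let $i(\gamma_y,m)$ be the Maslov-type index of $\gamma_y$ on $[0,m\tau]$. Since $H''$ is positive definite, $i(\gamma_y,m)=i(y^m)+n$; see \cite[Chapter 15]{Lon}. By \eqref{4.1}, both $i(y^m)$ and $i(y^m)+\nu(y^m)$ are non-decreasing in $m$. Let $\hat i(y)=\lim i(y^m)/m$ be the mean index. The iteration inequality \cite[Theorem 10.1.2]{Lon} reads
\begin{equation}\label{5.1}
m\,\hat i(y)-2n\le i(y^m),\qquad i(y^m)+\nu(y^m)\le m\,\hat i(y).
\end{equation}

Let $S^+$ be the splitting number $S^+(1)$ of $\gamma_y(\tau)$. For $0<\theta<1$, let $S_\theta$ be its splitting number $S^-(e^{2\pi\sqrt{-1}\theta})$. These are non-negative integers, and $S_\theta=0$ unless $e^{2\pi\sqrt{-1}\theta}$ is an eigenvalue. The matrix $\gamma_y(\tau)$ is the identity on the symplectic plane spanned by $y(0)$ and $\dot y(0)$. Hence $S^+\ge1$ by \cite[Lemma 6.4]{WHL}.

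Put $\varsigma(x)=2\lceil x\rceil-2x-1$. This function is $1$-periodic, and it is odd and continuous on $\R\setminus\Z$. The iteration formula of Long and Zhu \cite[Theorem 9.3.1]{Lon} can be written as
\begin{equation}\label{5.2}
i(\gamma_y,m)=m\,\hat i(y)-S^++\sum_\theta S_\theta\,\varsigma(m\theta),\qquad
\hat i(y)-2\sum_\theta S_\theta\,\theta\in\Z.
\end{equation}

We need the following form of the common index jump theorem of \cite{LoZ}; compare the index recurrence theorem in \cite{CGG1}. A subset of $\R^+$ is {\it relatively dense} if it meets every sufficiently long interval in $\R^+$.

\st{Lemma 5.1.} {\it For each $\delta\in(0,1)$ there is a relatively dense set of numbers $T$ with the following property. For every $j$ there are integers $m_j\ge2$ and $N_j$ such that
\begin{gather}
|m_j\tau_j-T|<\delta,\qquad |m_j\hat i(y_j)-2N_j|<\delta,\label{5.3}\\
i(y_j^{m_j+1})\ge2N_j,\qquad i(y_j^{m_j})+\nu(y_j^{m_j})\le2N_j,\label{5.4}\\
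i(y_j^{m_j-1})\le2N_j-2n-2,\qquad \nu(y_j^{m_j-1})=\nu(y_j).\label{5.5}
\end{gather}}

\st{Proof.} The return times of a linear flow on a torus to a neighborhood of $0$ are relatively dense. Apply this to the numbers $T/(2\tau_j)$ and $T\theta/\tau_j$ modulo $1$, where $e^{2\pi\sqrt{-1}\theta}$ runs through the unit eigenvalues of $\gamma_{y_j}(\tau_j)$. For a relatively dense set of $T$ we get even integers $m_j\ge2$ such that $m_j\tau_j-T$, and the distances from the $m_j\theta$ to $\Z$, are as small as we wish. In particular $m_j\theta\in\Z$ when $\theta$ is rational, which gives $\nu(y_j^{m_j-1})=\nu(y_j)$.

By \eqref{5.2}, $m_j\hat i(y_j)$ is close to an even integer $2N_j$. This gives \eqref{5.3}. The second part of \eqref{5.4} then follows from \eqref{5.1}.

The number $\varsigma((m_j\pm1)\theta)$ is close to $\pm\varsigma(\theta)$. Compare \eqref{5.2} for $m=m_j\pm1$ with \eqref{5.2} for $m=1$. Since indices are integers, we obtain
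$$i(\gamma_{y_j},m_j+1)=2N_j+i(\gamma_{y_j},1),\qquad
i(\gamma_{y_j},m_j-1)=2N_j-i(\gamma_{y_j},1)-2S^+.$$
The remaining inequalities follow from $i(\gamma_{y_j},1)\ge n$ and $S^+\ge1$. \hb

\subsection{Multiplicity of closed characteristics}

Put $\varrho_j=\hat i(y_j)/\tau_j$. Fix $\delta$ so small that $2\delta<\tau_1$, that $2\delta<\tau_j-\tau_1$ whenever $\tau_j>\tau_1$, and that \eqref{5.3} implies
\begin{equation}\label{5.6}
N_i=N_j\ \text{ if }\varrho_i=\varrho_j,\qquad\quad m_i\tau_i=m_j\tau_j\ \text{ if }\tau_i/\tau_j\text{ is rational}.
\end{equation}
From now on $T$ denotes a large number given by Lemma 5.1. The periods in $[T-\delta,T+\delta]$ are exactly the $m_j\tau_j$, and $T\pm\delta$ are regular.

\st{Proposition 5.2.} {\it For every regular $t>\tau_1$, the space $Y_t$ has the mod $2$ homology of a sphere of odd dimension $\sigma(t)$. For large $T$ we have $\sigma(T+\delta)=2N_j-1$ for some $j$.}

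\st{Proof.} First let $t=T+\delta$, and suppose $\widetilde H_l(Y_t)\ne0$. Choose $L\in(\tau_1,\tau_1+1)$ such that $t\pm L$ are regular. By Lemma 4.1(ii), the maps
$$\widetilde H_l(Y_{t-L})\to\widetilde H_l(Y_t)\to\widetilde H_l(Y_{t+L})$$
both vanish. Hence $H_{l+1}(Y_{t+L},Y_t)\ne0$ and $H_l(Y_t,Y_{t-L})\ne0$.

By \eqref{4.4}, the first group is accounted for by some $y_j^m$ with $m\ge m_j+1$. The second is accounted for by some $y_{j'}^{m'}$ with $m'\le m_{j'}$. Monotonicity of the indices and \eqref{5.4} give
$$2N_j-1\le l\le2N_{j'}-1.$$
The periods of $y_j^m$ and $y_{j'}^{m'}$ lie within $L$ of $t$. So by \eqref{4.4} and \eqref{5.1}, both $l-\varrho_jT$ and $l-\varrho_{j'}T$ are bounded independently of $T$. For large $T$ this forces $\varrho_j=\varrho_{j'}$. Then $l=2N_j-1$ by \eqref{5.6}.

Thus the reduced homology of $Y_{T+\delta}$ lies in odd degrees. The Euler characteristic is zero, so the reduced homology is one dimensional. This proves the assertions for $t=T+\delta$.

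Now let $t>\tau_1$ be any regular value. The Smith inequality \cite[Chapter III]{Bre} says that the total mod $2$ Betti number of the fixed set of an involution does not exceed that of the manifold. By Lemmas 4.1(i) and 4.2(i), it gives $b(s)\le b(2s)$ whenever $2s$ is regular. Note that $s$ is then regular too.

Choose $t'>t$ such that $[t,t']$ contains no period. By relative density, for large $\mu\in\N$ the interval $[2^\mu t,2^\mu t']$ contains one of the numbers $T+\delta$. Hence
$$b(t)=b\big(2^{-\mu}(T+\delta)\big)\le b(T+\delta)=2.$$
Since $Y_t$ is nonempty and has Euler characteristic zero, the proposition follows. \hb

\st{Proof of Theorem 1.3.} We may assume (F). Let $T_0>\tau_1$ be a period, and let $s<T_0<t$ be close to it. By Proposition 5.2 and the exact sequence of the pair, there are two cases.

In the first case $H_*(Y_t,Y_s)=0$ and $\sigma(t)=\sigma(s)$. In the second case the Poincar\'e polynomial of $(Y_t,Y_s)$ is $X^{\sigma(s)+1}+X^{\sigma(t)}$, and by \eqref{4.3} the two exponents are consecutive integers. In both cases
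\begin{equation}\label{5.7}
\sigma(t)-\sigma(s)\in\{0,2\}.
\end{equation}

Apply this to $T_0=(m_1-1)\tau_1$, and put $l_0=i(y_1^{m_1-1})$. By \eqref{5.5} and Proposition 4.3, the group $H_*(Y_t,Y_s)$ is nonzero in degrees $l_0$ and $l_0+1$. So we are in the second case, and $\sigma(t)\in\{l_0,l_0+1\}$.

There is no period in $(T_0,T-\delta]$. Indeed, if $\tau_j=\tau_1$ then $m_j=m_1$. If $\tau_j>\tau_1$, then
$$(m_j-1)\tau_j<T+\delta-\tau_j<T-\delta-\tau_1<T_0.$$
Using \eqref{5.5} again, we obtain
\begin{equation}\label{5.8}
l_0\le\sigma(T-\delta)\le l_0+1\le2N_1-2n-1.
\end{equation}

On the other hand, $\sigma(T+\delta)=2N_j-1$ for some $j$, and $0\le\sigma(T+\delta)-\sigma(T-\delta)\le2k$ by \eqref{5.7}. Together with \eqref{5.8}, \eqref{5.1} and \eqref{5.3}, this shows that $(\varrho_j-\varrho_1)T$ is bounded independently of $T$. For large $T$ we therefore have $\varrho_j=\varrho_1$, and hence $N_j=N_1$. It follows that
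$$\sigma(T+\delta)-\sigma(T-\delta)\ge2n.$$
By \eqref{5.7}, the interval $(T-\delta,T+\delta)$ contains at least $n$ distinct periods. So the numbers $m_1\tau_1,\dots,m_k\tau_k$ take at least $n$ distinct values, and $k\ge n$. By \eqref{5.6}, distinct values come from prime periods with irrational ratio. \hb

\st{Proof of Theorem 1.1.} Theorem 1.3 excludes all values below $n$. An irrational ellipsoid realizes $n$, and a round sphere realizes $+\infty$. Theorem 1.2 realizes $n+k$ for every $k\in\N$. \hb

\end{document}
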